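\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\Core}{\textsc{Core}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\vb}{\bar v}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{mechanism}{Mechanism}

\title{Lookahead Auctions are Approximately Revenue-Optimal\\ for Correlated Subadditive Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study revenue maximization for many subadditive bidders whose types are not independent. The constant-factor approximation of Cai, Chen and Wu~\cite{CCW23} requires independence both across items and across bidders. We show that independence across bidders can be dropped entirely. If the items are independent, and the bidders' signals about each item are \emph{correlated arbitrarily}, then a deterministic dominant-strategy auction earns a \emph{constant fraction} of the revenue of the best randomized dominant-strategy auction. Such a guarantee was known for additive bidders~\cite{Yao15} and, to our knowledge, was open even for unit-demand bidders.

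Independence across items can be relaxed too. If conditioning on the other items changes the probabilities of one item's signals by a factor of at most $\Gamma$, our ratio is $O(1+\log\Gamma)$, and this order is optimal for deterministic auctions. For independent bidders with dependent items, the same ratio holds against the optimal Bayesian mechanism. This extends the single-buyer theorem of Livanos, Patton and Singla~\cite{LPS24} for Markov random fields to any number of bidders. Our auctions are item pricings and weighted VCG auctions with entry fees.
\end{abstract}

\section{Introduction}

Myerson~\cite{Mye81} found the optimal way to sell one item to independent bidders. No comparable description exists for several items, where optimal mechanisms may need lotteries and arbitrarily long menus~\cite{BCKW15,HN19}. A large literature has therefore looked for mechanisms of a simple form that earn a constant fraction of the optimum. It succeeded for unit-demand bidders~\cite{CHMS10}, additive bidders~\cite{BILW14,Yao15,CDW16} and XOS bidders~\cite{CZ17}. For subadditive bidders and $m$ items, D\"utting, Kesselheim and Lucier~\cite{DKL20} gave a truthful $O(\log\log m)$-approximation. Cai, Chen and Wu~\cite{CCW23} then obtained a constant, at a suitable equilibrium of a simultaneous auction.

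While the valuations have grown more general, the distributions have not. Each of $n$ bidders has a signal about each of $m$ items, and the results for non-additive bidders take all $nm$ signals to be independent. Yet bidders who inspect the same advertising slot or oil tract rarely form independent opinions of it. For one item, Ronen's lookahead auction~\cite{Ron01} is a $2$-approximation under arbitrary correlation, and Yao~\cite{Yao15} extended this idea to additive bidders with independent items. His auction offers each item only to the bidder who values it most. That rule breaks down without additivity, since one unit-demand bidder can then block every item. The tools built for non-additive bidders (ex ante relaxations, prophet inequalities and equilibrium arguments) all use the independence of a bidder's type from the competition she faces. This leaves a basic question:
\begin{equation}\tag{*}\label{q1}
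\parbox{0.86\textwidth}{\centering\emph{Is a constant-factor approximation possible for non-additive bidders when the \textbf{bidders are arbitrarily correlated}?}}
\end{equation}

Dependence across items is a different matter. If it is unrestricted, no deterministic mechanism has a finite guarantee~\cite{BCKW15,HN19}. Cai and Oikonomou~\cite{CO21} proposed to model limited dependence by a Markov random field (MRF) of maximum weighted degree $\Delta$. Livanos, Patton and Singla~\cite{LPS24} proved an $O(1+\Delta)$-approximation in this model. Both papers consider a single buyer.
\begin{equation}\tag{**}\label{q2}
\parbox{0.86\textwidth}{\centering\emph{With \textbf{many bidders}, how does the guarantee degrade as the \textbf{items become dependent}?}}
\end{equation}

We answer both questions for all subadditive valuations.

\subsection{Our Contributions}

Our auctions come in two forms. In both, each bidder chooses from a menu that does not depend on her own report.
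\begin{description}
\item[Lookahead pricing:] Each bidder has a fixed \emph{handicap}. An item can go only to the bidder whose value for it, less her handicap, is highest. She is offered the optimal price given the other reports. For independent bidders we use a sequential version (Mechanism~\ref{mech:look}).
\item[Sampled VCG:] A random subset of the bidders takes part in a VCG auction with random weights and entry fees. Some of the excluded bidders act as \emph{phantoms}, who affect the prices but receive nothing (Mechanism~\ref{mech:vcg}).
\end{description}
Call the items \emph{$\Gamma$-bounded} if conditioning on the other items in two different ways changes the probabilities for any one item by a factor of at most $\Gamma$. Independent items have $\Gamma=1$, and an MRF has $\Gamma\le e^{4\Delta}$.

\medskip
\noindent\hfil\begin{minipage}{0.94\textwidth}
\textbf{Main Contribution:} For any number of subadditive bidders, a deterministic, dominant-strategy, ex post individually rational auction of one of these forms is an $O(1+\log\Gamma)$-approximation to the optimal revenue (Theorem~\ref{thm:main}) in two settings:
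\begin{itemize}
\item The items are $\Gamma$-bounded and the bidders' signals about each item are correlated arbitrarily. The benchmark is the best randomized dominant-strategy mechanism.
\item The bidders are independent and each bidder's signals are $\Gamma$-bounded. The benchmark is the best Bayesian incentive compatible mechanism.
\end{itemize}
In both settings, deterministic mechanisms must lose a factor $\Omega(\log\Gamma)$ (Theorem~\ref{thm:lower}).
\end{minipage}
\medskip

The benchmarks differ for a reason. With correlated bidders, Bayesian mechanisms can generically extract the full surplus through side bets~\cite{CM88}, so we follow~\cite{Ron01,Yao15} and compare with dominant-strategy, ex post individually rational mechanisms. The two settings meet in the model of~\cite{CCW23}. There our theorem gives a constant factor in dominant strategies, although with a larger constant than theirs. Table~\ref{tab} compares the results. We work with finite type spaces, do not optimize constants, and make no claim about running time.

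\paragraph{Our Techniques.} As in earlier work, we bound the optimum by a tail, which item prices recover, and a core, which is the welfare of Lipschitz versions of the valuations. Three steps must be done differently.

First, the handicaps are Lagrange multipliers for the requirement that each bidder rarely ranks first on any item. They stop a bidder from blocking many items. They also serve as the Lipschitz constants of the core, so Yao's comparison with the highest rival can be made item by item.

Second, we need a substitute for the $c$-efficiency property of~\cite{CCW23}. That property rests on the argument of Feldman et al.~\cite{FFGL13}, in which a bidder competes against an independent copy of her rivals. We use two disjoint random groups of the \emph{actual} rivals instead. If the groups compete for items, VCG earns revenue. If they do not, one group leaves half of a third party's value untouched. This holds profile by profile, so correlation is irrelevant.

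Third, utility at VCG prices is not subadditive and need not concentrate, so an entry fee alone cannot collect it. We show that the part which disappears when prices are multiplied by $O(\Gamma^2)$ is collected by a random weight. The remaining part comes from cheap bundles, and a stopping-time argument confines it to few scales.

\begin{table}[t]
\centering\small
\caption{Revenue approximations without independence. Our results are for many subadditive bidders.}
\label{tab}
\begin{tabular}{|l|l|l|c|}
\hline
Bidders & Items & Earlier work & This paper\\ \hline
independent & independent & $O(1)$ at an equilibrium~\cite{CCW23} & $O(1)$\\ \hline
correlated & independent & $O(1)$ for additive bidders~\cite{Yao15} & $O(1)$\\ \hline
independent & MRF & $O(1+\Delta)$ for one bidder~\cite{LPS24} & $O(1+\Delta)$\\ \hline
correlated & $\Gamma$-bounded & --- & $\Theta(1+\log\Gamma)$\\ \hline
\end{tabular}
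\end{table}

\paragraph{Interdependent values.} The guarantee extends to bidders whose values also contain a separable term that depends on the other bidders' signals, as in common-value models. Appendix~\ref{app:inter} gives the statement and its proof.

\subsection{Additional Related Work}

\paragraph{Correlated bidders.} For one item, the complexity of optimal auctions under correlation is studied in~\cite{PP11,DFK11}. Chawla, Fu and Karlin~\cite{CFK14} extend lookahead auctions to matroid constraints and interdependent values, for single-parameter bidders.

\paragraph{Welfare with subadditive bidders.} Correa and Cristi~\cite{CC23} proved a constant-factor prophet inequality by a fixed-point version of the independent-copy argument. Efficient and single-sample versions have since appeared~\cite{M26,CD26}. These results concern welfare and assume independent bidders.

\paragraph{Ideas that we borrow.} Our upper bound on revenue follows the favorite-item decomposition of~\cite{CDW16,CZ17} and uses the price-discounting argument found in~\cite{RW15}. Dualizing ex ante constraints is in the spirit of~\cite{Ala11}. Weighted VCG auctions were used for revenue in~\cite{LS05}, and prices spread over logarithmically many scales in~\cite{BBM08,LPS24}. We also use Owen's formula for the derivative of a multilinear extension~\cite{Owe72} and the stopping-time argument of Hoffmann-J{\o}rgensen~\cite{HJ74}. Our lower bound adapts the construction of Briest et al.~\cite{BCKW15}.

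\section{Preliminaries}

\paragraph{Types and Valuation Functions.} Bidder $i\in[n]$ has a type $t_i=(t_{ij})_{j\in[m]}$, where the signal $t_{ij}$ lies in a finite set. We write $t^{(j)}=(t_{1j},\dots,t_{nj})$ for all the signals about item $j$. Utilities are quasi-linear. Valuations satisfy the conditions of Rubinstein and Weinberg~\cite{RW15}, without their independence requirement.

\begin{definition}\label{def:val}
A function $v(t,S)\ge0$ with $v(t,\emptyset)=0$ is a \emph{subadditive valuation} if it depends only on the signals of the items in $S$, is monotone in $S$, and satisfies $v(t,S\cup S')\le v(t,S)+v(t,S')$.
\end{definition}

Bidder $i$ has a subadditive valuation $v_i$, and $V_{ij}=v_i(t_i,\{j\})$. We omit the type when it is clear.

\paragraph{Dependence.} The following notion measures dependence across items.

\begin{definition}
A finitely supported random vector $(X_1,\dots,X_m)$ is \emph{$\Gamma$-bounded} if its support is a product set and, for all $j$, all $x$, and all $y,y'$ in the support of $X_{-j}$,
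\[\Pr[X_j=x\mid X_{-j}=y]\le\Gamma\cdot\Pr[X_j=x\mid X_{-j}=y'].\]
\end{definition}

By averaging, the same inequality holds when we condition on any two positive-probability events determined by $X_{-j}$, including the sure event. We round $\Gamma$ up to an integer. An MRF has probabilities proportional to $\exp(\sum_j\psi_j(x_j)+\sum_e\psi_e(x_e))$, where $e$ ranges over hyperedges. Its maximum weighted degree is $\Delta=\max_{j,x}|\sum_{e\ni j}\psi_e(x_e)|$. Each of its conditional laws is within a factor $e^{2\Delta}$ of the law proportional to $e^{\psi_j}$, so it is $e^{4\Delta}$-bounded.

\paragraph{Settings and Benchmarks.} A mechanism maps reports to a random allocation of disjoint bundles $S_i$ and to expected payments $p_i$, which may be negative.
\begin{description}
\item[Setting C (correlated bidders).] The vector $(t^{(1)},\dots,t^{(m)})$ is $\Gamma$-bounded. Nothing is assumed about the law of each $t^{(j)}$. Here $\OPT$ is the supremum of the expected revenue over mechanisms such that, for all $i$ and all profiles $t$ and $t'=(t_i',t_{-i})$ in the support,
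\[\E[v_i(t_i,S_i(t))]-p_i(t)\ \ge\ \max\big\{0,\ \E[v_i(t_i,S_i(t'))]-p_i(t')\big\}.\]
The expectations are over the mechanism's coins.
\item[Setting I (independent bidders).] The types $t_1,\dots,t_n$ are independent and each is $\Gamma$-bounded. Here $\OPT$ is the supremum over Bayesian incentive compatible, interim individually rational mechanisms.
\end{description}
Our own mechanisms are \emph{universally truthful}: for every outcome of their coins, they are dominant-strategy incentive compatible (DSIC) and ex post individually rational (IR).

\begin{lemma}\label{lem:cond}
In both settings, $t_i$ is $\Gamma^2$-bounded conditional on $t_{-i}$. Moreover, the law of $t_{ij}$ given all other signals is pointwise at most $\Gamma^2$ times its law given $t^{(j)}_{-i}$.
\end{lemma}

The proofs of Lemmas~\ref{lem:cond}, \ref{lem:handicap} and~\ref{lem:cap} are short and appear in Appendix~\ref{app:missing}.

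\section{Our Mechanisms and Main Theorem}

\subsection{Our Mechanisms}

Fix $\varepsilon>0$, and let $\kappa=1/(2\Gamma^3)$ and $K=24\Gamma^2$.

\paragraph{Lookahead Pricing.} To break ties, draw independent noise $\xi_{ij}$ uniformly from $[0,\varepsilon]$. Given handicaps $\lambda_i\ge0$, define scores and thresholds by
\[s_{ij}=V_{ij}-\lambda_i-\xi_{ij},\qquad \beta_{ij}=\lambda_i+\xi_{ij}+\max\Big\{0,\max_{i'\ne i}s_{i'j}\Big\}.\]
Bidder $i$ \emph{leads} item $j$ if $V_{ij}>\beta_{ij}$, that is, if her score is positive and highest. For almost every $\xi$, the numbers $0,s_{1j},\dots,s_{nj}$ are distinct at every report profile. We ignore the other values of $\xi$.

\begin{lemma}\label{lem:handicap}
There are handicaps such that $\sum_j\Pr[i\text{ leads }j]\le\kappa$ for every $i$, with equality if $\lambda_i>0$.
\end{lemma}

We fix these handicaps and write $\Lambda=\sum_i\lambda_i$.

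\begin{mechanism}[Lookahead pricing]\label{mech:look}
Let $P_{ij}$ be the smallest $z\ge\beta_{ij}$ that maximizes $z\Pr[V_{ij}\ge z\mid t_{-i}]$. If $t_{-i}$ has probability zero, let $P_{ij}=\beta_{ij}$. Bidder $i$ buys a bundle that maximizes $v_i(S)-\sum_{j\in S}P_{ij}$, with ties broken toward larger bundles.

In the \emph{sequential version}, the bidders are visited in a fixed order. For each bidder $i$, we draw fresh noise and \emph{simulate} her rivals by drawing each of their signals independently from its marginal. We compute her prices $P_{ij}$ against these rivals, and offer her each unsold item independently with probability $1/2$.
\end{mechanism}

By subadditivity, every item in a utility-maximizing bundle has $V_{ij}\ge P_{ij}\ge\beta_{ij}$. So a bidder buys only items that she leads, and the allocation is feasible. We let $\M_1$ be lookahead pricing in Setting~C, and its sequential version in Setting~I.

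\paragraph{Sampled VCG.} The \emph{capped valuation} of bidder $i$ is
\[\vb_i(t_i,S)=\min_{A\subseteq S}\big\{v_i(t_i,S\setminus A)+\lambda_i|A|\big\}.\]

\begin{lemma}\label{lem:cap}
The function $\vb_i$ is a subadditive valuation with $\vb_i\le v_i$. For all $S$ and $j$,
\[\vb_i(S)\le\vb_i(S\setminus\{j\})+\lambda_i\qquad\text{and}\qquad v_i(S)\le\vb_i(S)+\sum_{k\in S}(V_{ik}-\lambda_i)^+.\]
\end{lemma}

\begin{mechanism}[Sampled VCG with parameters $q,\phi\in{[0,1]}$ and entry fees $e_i$]\label{mech:vcg}\leavevmode
\begin{enumerate}
\item Independently, each bidder is \emph{active} with probability $q$, a \emph{phantom} with probability $(1-q)\phi$, and absent otherwise. Each bidder also gets an independent multiplier $a_i$. With probability $1/2$ it is $1$, and otherwise $\ln a_i$ is uniform on $(0,\ln K]$.
\item An active bidder is given the bid $v_i(t_i,\cdot)/a_i$, and a phantom the bid $\vb_i(t_i,\cdot)$. Choose an allocation $(S_i)$ that maximizes the total bid. Items assigned to phantoms stay unsold.
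\item Let $W_{-i}(U)$ be the maximum total bid of the bidders other than $i$ for the items in $U$. Set $\Pi_i(S)=W_{-i}([m])-W_{-i}([m]\setminus S)$.
\item An active bidder receives $S_i$ and pays $a_i\Pi_i(S_i)+e_i$ if this leaves her nonnegative utility. Everyone else receives nothing and pays nothing.
\end{enumerate}
\end{mechanism}

The function $\Pi_i$ is monotone, with $\Pi_i(\emptyset)=0$. It is determined by the \emph{context} $\omega_i$, which consists of $q$, $\phi$, $t_{-i}$, and the roles and multipliers of the other bidders. Let
\[u_i(a)=\max_S\{v_i(t_i,S)-a\Pi_i(S)\}.\]
For an active bidder, $S_i$ attains $u_i(a_i)$. Hence the mechanism is universally truthful whenever $e_i$ depends only on $\omega_i$ and $a_i$. We use two instances.
\begin{itemize}
\item $\M_2$ has $\phi=0$ and no fees. The parameter $q$ has density $1/(2q^2)$ on $[1/4,1/2]$.
\item $\M_3$ has $q=1/4$, and $\phi$ is uniform on $[0,1]$. If $a_i=1$, the fee $e_i\ge0$ maximizes $e\Pr[u_i(1)\ge e\mid\omega_i]$. If $a_i>1$, or if $t_{-i}$ has probability zero, there is no fee.
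\end{itemize}

\subsection{Main Theorem}

\begin{theorem}\label{thm:main}
In both Setting C and Setting I, for every $\varepsilon>0$,
\[\OPT\le160\,\Rev(\M_1)+4\,\Rev(\M_2)+672(1+\ln\Gamma)\,\Rev(\M_3)+2m\varepsilon .\]
Consequently, fixing the coins of one of these mechanisms gives a deterministic, DSIC, ex post IR auction with revenue at least $\OPT/(837(1+\ln\Gamma))$.
\end{theorem}

The case $\Gamma=1$ of Setting C answers~\eqref{q1}, and Setting I answers~\eqref{q2} for MRFs.

\begin{corollary}
For independent items and arbitrarily correlated subadditive bidders, a deterministic DSIC auction earns at least $1/837$ of the optimal randomized dominant-strategy revenue.
\end{corollary}

\begin{corollary}
For independent subadditive bidders whose types are MRFs of maximum weighted degree at most $\Delta$, a deterministic DSIC auction is an $O(1+\Delta)$-approximation to the optimal Bayesian revenue.
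\end{corollary}

The dependence on $\Gamma$ cannot be improved. The next theorem is proved in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}
For every sufficiently large $\Gamma$, there is a single unit-demand bidder with a $\Gamma$-bounded type from whom every universally truthful mechanism earns $O(\OPT/\log\Gamma)$.
\end{theorem}

\section{Revenue of Our Mechanisms}

\subsection{Lookahead Pricing}

Let $L_{ij}=\E[P_{ij}\ind\{V_{ij}\ge P_{ij}\}]$ and $L=\sum_{i,j}L_{ij}$. By the choice of $P_{ij}$,
\begin{equation}\label{eq:candidate}
\E[Q\,\ind\{V_{ij}\ge Q\}]\le L_{ij}\quad\text{for every price $Q\ge\beta_{ij}$ determined by $t_{-i}$ and $\xi$.}
\end{equation}
Let $Y_j$ and $Y_j^{(2)}$ be the largest and second largest of $0,0,s_{1j},\dots,s_{nj}$.

\begin{lemma}\label{lem:L}
We have $\kappa\Lambda+\sum_j\E[Y^{(2)}_j]\le L$. Also, $x\Pr[Y_j\ge x]\le\sum_iL_{ij}$ for all $j$ and all $x>0$.
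\end{lemma}
\begin{proof}
If $i$ leads $j$, then $\beta_{ij}\ge\lambda_i+Y_j^{(2)}$. If nobody leads $j$, then $Y_j^{(2)}=0$. The first claim now follows from~\eqref{eq:candidate} with $Q=\beta_{ij}$ and from Lemma~\ref{lem:handicap}. For the second, take $Q=\max\{\beta_{ij},\lambda_i+\xi_{ij}+x\}$. This price is at least $x$, and it is met exactly when $i$ leads $j$ with score at least $x$.
\end{proof}

In Setting I, replacing the rivals of $i$ by simulated rivals gives an instance of Setting C with the same $\Gamma$. The replacement preserves the law of each $t^{(j)}$, and $V_{ij}$ remains independent of the rivals. It therefore preserves $\Pr[i\text{ leads }j]$ and $L_{ij}$.

\begin{lemma}\label{lem:collision}
In Setting C, fix $i$ and $j$. For each $k\ne j$, let $Q_k\ge\beta_{ij}$ be determined by $\xi$ and the signals other than $t_{ij}$. Then
\[\sum_{k\ne j}\E\big[Q_k\,\ind\{V_{ij}\ge Q_k\}\,\ind\{i\text{ leads }k\}\big]\le L_{ij}/2 .\]
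The same holds in Setting I when the rivals of $i$ are simulated.
\end{lemma}
\begin{proof}
Let $R=\max_{z\ge\beta_{ij}}z\Pr[V_{ij}\ge z\mid t^{(j)}_{-i}]$. This depends only on the signals and noise of item $j$, and $\E[R]\le L_{ij}$ by~\eqref{eq:candidate}. Condition on everything except $t_{ij}$. By Lemma~\ref{lem:cond}, the $k$th term is at most $\Gamma^2\E[R\,\ind\{i\text{ leads }k\}]$. Whether $i$ leads $k$ depends only on the signals and noise of item $k$. So, by $\Gamma$-boundedness, the term is at most $\Gamma^3\E[R]\Pr[i\text{ leads }k]$. Sum over $k$ and use $\Gamma^3\kappa=1/2$.
\end{proof}

\begin{lemma}\label{lem:M1}
$\Rev(\M_1)\ge L/8$.
\end{lemma}
\begin{proof}
Bidder $i$ buys item $j$ if it is offered to her, $V_{ij}\ge P_{ij}$, and she leads no other item. In Setting~C every item is offered, so Lemma~\ref{lem:collision} with $Q_k=P_{ij}$ gives revenue at least $L/2$.

In Setting I, bidder $i$ buys $j$ with probability at most $\frac12\Pr[i\text{ leads }j]$. These bounds sum over $i$ to at most $1/2$. Thus $j$ is unsold and offered to $i$ with probability at least $1/4$, independently of her type and her simulated rivals. The revenue is at least $\frac14\cdot\frac L2$.
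\end{proof}

\subsection{Sampled VCG}

For a set $A$ of bidders, let $W(A)$ be the maximum total bid when the bidders in $A$ are active and there are no phantoms. Let $F(q)=\E[W(A)]$, where $A$ contains each bidder independently with probability $q$. The expectation is also over types and multipliers.

\begin{lemma}\label{lem:M2}
$\Rev(\M_2)\ge2F(1/4)-F(1/2)$.
\end{lemma}
\begin{proof}
Since $a_i\ge1$, the revenue with active set $A$ is at least
\[\sum_{i\in A}\Pi_i(S_i)=W(A)-\sum_{i\in A}\big(W(A)-W(A\setminus\{i\})\big).\]
We have $F'(q)=\sum_i\E[W(A\cup\{i\})-W(A\setminus\{i\})]$. Given $q$, the displayed quantity therefore has expectation $F(q)-qF'(q)=-q^2(F(q)/q)'$. Integrating against $1/(2q^2)$ on $[1/4,1/2]$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:M3}
In $\M_3$, let $\rho_i=\max_{e\ge0}e\Pr[u_i(1)\ge e\mid\omega_i]$. Then
\[\Rev(\M_3)\ge\frac18\sum_i\E\Big[\rho_i+\frac{u_i(1)-u_i(K)}{\ln K}\Big].\]
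\end{lemma}
\begin{proof}
The role and multiplier of $i$, as far as being active is concerned, are independent of $(t_i,\omega_i)$. With probability $1/8$ she is active and $a_i=1$. Her expected fee given $\omega_i$ is then $\rho_i$.

With probability $1/8$ she is active and $a_i$ has density $1/(a\ln K)$ on $(1,K]$. The function $u_i(\cdot)$ is piecewise linear. Away from its finitely many breakpoints, her payment at multiplier $a$ is $-a\,u_i'(a)$. Its average is $(u_i(1)-u_i(K))/\ln K$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Define the core to be the optimal welfare under the capped valuations:
\[\Core=\E\Big[\max_{(S_i)\text{ disjoint}}\sum_i\vb_i(t_i,S_i)\Big].\]
We first bound $\OPT$ by $\Core$ and $L$. Section~\ref{sec:core} then bounds $\Core$. We start with one bidder and drop the index $i$. The next lemma needs no independence.

\begin{lemma}\label{lem:single}
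Consider a mechanism for one bidder that is truthful and IR, in expectation over its coins, on the support of her type. Let $S$ be her random bundle and $p(t)$ her expected payment. Fix numbers $\beta_j\ge\lambda$, and put
\[h_j=(\min\{V_j,\beta_j\}-\lambda)^+,\qquad d_j=(V_j-\beta_j)^+,\qquad r_j=\max_{z\ge\beta_j}(z-\beta_j)\Pr[V_j\ge z].\]
Then
\begin{equation}\label{eq:single}
\E[p]\le2\E\Big[\vb(S)+\sum_{j\in S}h_j\Big]+\lambda\sum_j\Pr[d_j>0]+2\sum_jr_j+2\sum_{j}\sum_{k\ne j}\E\big[d_k\ind\{d_j\ge d_k\}\big].
\end{equation}
\end{lemma}
\begin{proof}
Fix an item $j$. For each type $t$, let
\[\pi(t)=\Pr[j\in S\mid t],\qquad g(t)=p(t)-\beta_j\pi(t),\qquad \delta_j(t)=\E[v(t,S\setminus\{j\})\mid t].\]
We build a menu for item $j$ alone. It contains the null option. For each $t'$ with $g(t')>0$, it also offers the item with probability $\pi(t')$ at price $\beta_j\pi(t')+g(t')/2$. Let $\psi_j(V_j)\ge0$ be the profit that this menu earns from a buyer of value $V_j$ when the item costs $\beta_j$ to produce. For one buyer and one item, a posted price maximizes expected profit~\cite{Mye81}. Hence $\E[\psi_j(V_j)]\le r_j$.

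We claim that every type satisfies
\begin{equation}\label{eq:discount}
g(t)\le2\psi_j(V_j)+2\delta_j(t).
\end{equation}
We may assume $g(t)>0$. Let $(\pi',g')$ describe the option chosen by value $V_j$, with $(0,0)$ for the null option. Then $\psi_j(V_j)=g'/2$ and
\[(V_j-\beta_j)\pi'-g'/2\ \ge\ (V_j-\beta_j)\pi(t)-g(t)/2 .\]
In the original mechanism, type $t$ values her own lottery at no more than $V_j\pi(t)+\delta_j(t)$, by subadditivity. By monotonicity, she values any lottery that contains $j$ with probability $\pi'$ at no less than $V_j\pi'$. Truthfulness, or IR in the case of the null option, gives
\[(V_j-\beta_j)\pi(t)+\delta_j(t)-g(t)\ \ge\ (V_j-\beta_j)\pi'-g'.\]
Adding the two inequalities proves~\eqref{eq:discount}.

Note that $(V_k-\lambda)^+=h_k+d_k$ for all $k$. If every $d_k$ is zero, IR and Lemma~\ref{lem:cap} give $p(t)\le\E[\vb(S)+\sum_{k\in S}h_k\mid t]$. Otherwise let $j$ maximize $d_j$. Then $\beta_j=\lambda+h_j$. Using~\eqref{eq:discount} for this $j$, and Lemma~\ref{lem:cap} to bound $\delta_j(t)$, we get
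\[p(t)\le\lambda+2\E\Big[\vb(S)+\sum_{k\in S}h_k\ \Big|\ t\Big]+2\psi_j(V_j)+2\sum_{k\ne j}d_k .\]
Taking expectations gives~\eqref{eq:single}.
\end{proof}

\begin{lemma}\label{lem:benchmark}
In both settings, $\OPT\le2\,\Core+8L+2m\varepsilon$.
\end{lemma}
\begin{proof}
Fix a mechanism that is admissible in the definition of $\OPT$.

\emph{Setting C.} For each $i$, condition on $t_{-i}$ and $\xi$, and apply Lemma~\ref{lem:single} with $\lambda_i$ and the thresholds $\beta_{ij}$. Take expectations and sum over $i$. We bound the resulting terms in order.
\begin{enumerate}
\item The bundles are disjoint, so $\E[\sum_i\vb_i(S_i)]\le\Core$.
\item We have
\begin{equation}\label{eq:h}
h_{ij}=\Big(\xi_{ij}+\min\Big\{s_{ij},\ \max\{0,\max_{i'\ne i}s_{i'j}\}\Big\}\Big)^+\le Y_j^{(2)}+\varepsilon .
\end{equation}
By disjointness and Lemma~\ref{lem:L}, $\E[\sum_i\sum_{j\in S_i}h_{ij}]\le L+m\varepsilon$.
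\item The event $d_{ij}>0$ says that $i$ leads $j$. So $\sum_i\lambda_i\sum_j\Pr[d_{ij}>0]=\kappa\Lambda\le L$.
\item By~\eqref{eq:candidate}, $\E[r_{ij}]\le L_{ij}$.
\item With $Q_k=\beta_{ij}+d_{ik}$, we have $d_{ik}\ind\{d_{ij}\ge d_{ik}\}\le Q_k\ind\{V_{ij}\ge Q_k\}\ind\{i\text{ leads }k\}$. By Lemma~\ref{lem:collision}, these terms have total expectation at most $L/2$.
\end{enumerate}
The revenue is thus at most $2\,\Core+6L+2m\varepsilon$.

\emph{Setting I.} Draw one simulated profile, with its own noise, independently of everything else. Let $s'_{ij}$ be its scores and $Y'_j=\max\{0,\max_is'_{ij}\}$. Apply Lemma~\ref{lem:single} to the interim mechanism of bidder $i$, with thresholds $\lambda_i+\xi_{ij}+\max\{0,\max_{i'\ne i}s'_{i'j}\}$. These are her thresholds against simulated rivals, so steps 1, 3, 4 and 5 are unchanged.

In step 2, \eqref{eq:h} becomes $h_{ij}\le\min\{Y_j,Y'_j\}+\varepsilon$. The variables $Y_j$ and $Y'_j$ are independent and identically distributed. With $L_j=\sum_iL_{ij}$, Lemma~\ref{lem:L} gives
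\[\E[\min\{Y_j,Y_j'\}]\le\int_0^\infty\min\{1,L_j/x\}^2\,dx=2L_j .\]
Step 2 now gives $2L+m\varepsilon$, and the revenue is at most $2\,\Core+8L+2m\varepsilon$.
\end{proof}

\subsection{The Analysis of the \textsc{Core}}\label{sec:core}

In $\M_3$, define the \emph{capped utility} of bidder $i$ as
\[Z_i=\max_S\{\vb_i(t_i,S)-\Pi_i(S)\}.\]
It equals the increase in the maximum total bid when $i$ joins the other bidders as a phantom. We show that the capped utilities are large unless $\M_2$ earns high revenue, and then that $\M_3$ collects them. The first step makes no assumption on the distribution.

\begin{lemma}\label{lem:mirror}
$\Core\le3\sum_i\E[Z_i]+2\,\Rev(\M_2)$.
\end{lemma}
\begin{proof}
Let $W(A,B)$ be the maximum total bid when the bidders in $A$ are active and those in $B$ are phantoms. Let $G(\phi)$ be the expectation of $W(A,B)-W(A)$ in $\M_3$, given $\phi$. Raising $\phi$ turns each bidder from absent to phantom at rate $3/4$. Hence $G'(\phi)=\frac34\sum_i\E[Z_i\mid\phi]$. Since $G(0)=0$ and $\phi$ is uniform,
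\begin{equation}\label{eq:G}
\sum_i\E[Z_i]=\tfrac43\,G(1).
\end{equation}

Place each bidder independently in $A$, $A'$ or $B$ with probabilities $1/4$, $1/4$ and $1/2$. Take an allocation that attains $W(A\cup A')$. Let $U$ and $U'$ be the disjoint sets of items that it gives to $A$ and to $A'$. Let $(S_i^*)$ be the allocation in the definition of $\Core$.

To bound $W(A,B)$ from below, let the bidders in $A$ keep their items and give $S_i^*\setminus U$ to each $i\in B$. Do the same for $A'$ with $U'$. As $U\cap U'=\emptyset$, subadditivity gives $\vb_i(S_i^*\setminus U)+\vb_i(S_i^*\setminus U')\ge\vb_i(S_i^*)$. Therefore
\[W(A,B)+W(A',B)\ \ge\ W(A\cup A')+\sum_{i\in B}\vb_i(S_i^*).\]
Subtract $W(A)+W(A')$ and take expectations. Adding phantoms cannot lower the maximum total bid, so the left side becomes at most $2G(1)$. By Lemma~\ref{lem:M2},
\[2G(1)\ \ge\ F(1/2)-2F(1/4)+\Core/2\ \ge\ \Core/2-\Rev(\M_2).\]
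Combining this with~\eqref{eq:G} proves the lemma.
\end{proof}

The second step concerns one bidder and an arbitrary menu. It needs the following bound on how far conditioning can raise a subadditive function.

\begin{lemma}\label{lem:compare}
Let $t=(t_1,\dots,t_m)$ be $N$-bounded for a positive integer $N$, and let $f$ be a subadditive valuation. For all $k$ and all $z>0$,
\[\Pr\big[f(t,\{k+1,\dots,m\})\ge z\ \big|\ t_1,\dots,t_k\big]\le N\cdot\Pr\big[f(t,[m])\ge z/N\big].\]
\end{lemma}
\begin{proof}
We generate two copies of the coordinates $j>k$, one coordinate at a time. The copy $\tau$ follows the conditional law and the copy $\tau'$ follows the unconditional law. At step $j$, let $\mu$ and $\mu'$ be their laws for coordinate $j$, given their respective pasts. By $N$-boundedness, $\mu\le N\mu'$.

Draw $\tau_j\sim\mu$. Independently, with probability $1/N$, put $j$ in a set $R$ and let $\tau'_j=\tau_j$. Otherwise draw $\tau'_j$ from the normalization of $\mu'-\mu/N$. Both copies have the correct laws, and $R$ is independent of $\tau$.

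The set $R$ is distributed as one class of a uniformly random $N$-coloring of $\{k+1,\dots,m\}$. If $f(\tau,\{k+1,\dots,m\})\ge z$, then by subadditivity every coloring has a class of value at least $z/N$. In that case, by symmetry, $f(\tau',R)=f(\tau,R)\ge z/N$ with probability at least $1/N$. Monotonicity of $f$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:extract}
Let a bidder have a $\Gamma^2$-bounded type, a subadditive valuation $v$, and capped valuation $\vb$ with handicap $\lambda$. Let $\Pi$ be monotone with $\Pi(\emptyset)=0$. Define
\[u(a)=\max_S\{v(S)-a\Pi(S)\},\qquad Z=\max_S\{\vb(S)-\Pi(S)\},\qquad\rho=\max_{e\ge0}e\Pr[u(1)\ge e].\]
Then
\[\E[Z]\le14(1+\ln\Gamma)\Big(\rho+\frac{\E[u(1)-u(K)]}{\ln K}\Big)+2\kappa\lambda .\]
\end{lemma}
\begin{proof}
Write $N=\Gamma^2$, so that $K=24N$. Both $Z$ and $u(K)$ lie in $[0,u(1)]$. We may thus assume $\rho>0$, and we have
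\begin{equation}\label{eq:split}
Z\le u(1)-u(K)+\min\{u(K),Z\}.
\end{equation}
Let $x_0=32N^2\rho+2\lambda$. We will show that for all $x\ge x_0$,
\begin{equation}\label{eq:tail}
\Pr[u(K)\ge x,\ Z\ge x]\le\tfrac14\Pr[Z\ge x/2]+32N^2\rho^2/x^2 .
\end{equation}
Fix such an $x$, and let $E_j$ be the event that $V_j-\Pi(\{j\})\ge x/4$.

\emph{Case 1: some $E_j$ occurs.} Each $E_j$ implies $u(1)\ge x/4$, so their union has probability at most $4\rho/x\le1/8$. Given that none of the earlier events occurs, $E_j$ has probability at least $\Pr[E_j]/N$. Hence $1-4\rho/x\le\exp(-\sum_j\Pr[E_j]/N)$, which gives $\sum_j\Pr[E_j]\le8N\rho/x$.

Let $Z_{-j}$ be defined like $Z$, but over bundles that avoid $j$. It does not depend on $t_j$. By Lemma~\ref{lem:cap} and the monotonicity of $\Pi$, we have $Z-\lambda\le Z_{-j}\le Z$. Since $x\ge2\lambda$,
\[\sum_j\Pr[E_j,\ Z\ge x]\le\sum_jN\Pr[E_j]\Pr[Z_{-j}\ge x/2]\le\frac{8N^2\rho}{x}\Pr[Z\ge x/2]\le\tfrac14\Pr[Z\ge x/2].\]

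\emph{Case 2: no $E_j$ occurs.} For $y\in\{x,2x,4x,\dots\}$, let
\[f_y(U)=\max\{v(S):S\subseteq U,\ \Pi(S)\le y/(12N)\}.\]
Since $\Pi$ is monotone, $f_y$ is a subadditive valuation. Also $u(1)\ge f_y([m])-y/(12N)$, so
\begin{equation}\label{eq:f}
\Pr[f_y([m])\ge y/3]\le4\rho/y\qquad\text{and}\qquad\Pr[f_y([m])\ge y/(3N)]\le4N\rho/y .
\end{equation}
Suppose that $u(K)\ge x$ is attained by $S$. Choose $y$ with $y\le v(S)<2y$. Then $\Pi(S)\le v(S)/K<y/(12N)$, so $f_y([m])\ge y$. Moreover $f_y(\{j\})<y/3$ for all $j$, as otherwise $E_j$ would occur. Let $k$ be the first index with $f_y([k])\ge y/3$. By subadditivity, $f_y([k])<2y/3$, and so $f_y(\{k+1,\dots,m\})\ge y/3$.

For a fixed $y$, such a first index exists with probability at most $4\rho/y$, by~\eqref{eq:f}. The event that it equals $k$ is determined by $t_1,\dots,t_k$. Given these signals, Lemma~\ref{lem:compare} and~\eqref{eq:f} show that the remaining items reach $y/3$ with probability at most $4N^2\rho/y$. Summing over $y$, the probability that $u(K)\ge x$ and no $E_j$ occurs is at most $\sum_y16N^2\rho^2/y^2\le32N^2\rho^2/x^2$. This proves~\eqref{eq:tail}.

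We integrate~\eqref{eq:tail} over $x\ge x_0$. For $x<x_0$ we use $\Pr[u(K)\ge x]\le\min\{1,\rho/x\}$. This gives
\[\E[\min\{u(K),Z\}]\le\rho+\rho\ln(x_0/\rho)+\tfrac12\E[Z]+\rho .\]
Now $x_0/\rho\le(32N^2/\kappa)(1+\kappa\lambda/\rho)$ and $32N^2/\kappa=64\Gamma^7$. Hence $\rho\ln(x_0/\rho)\le\rho\ln(64\Gamma^7)+\kappa\lambda$. By~\eqref{eq:split},
\[\E[Z]\le2\E[u(1)-u(K)]+\big(4+2\ln(64\Gamma^7)\big)\rho+2\kappa\lambda .\]
Both $2\ln K$ and $4+2\ln(64\Gamma^7)$ are at most $14(1+\ln\Gamma)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $H=1+\ln\Gamma$. Given the context $\omega_i$, the menu $\Pi_i$ is fixed, and $t_i$ is $\Gamma^2$-bounded by Lemma~\ref{lem:cond}. So Lemmas~\ref{lem:extract} and~\ref{lem:M3} give
\[\sum_i\E[Z_i]\le112H\,\Rev(\M_3)+2\kappa\Lambda .\]
By Lemma~\ref{lem:mirror} and $\kappa\Lambda\le L$,
\[\Core\le336H\,\Rev(\M_3)+2\,\Rev(\M_2)+6L .\]
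Lemma~\ref{lem:benchmark} then yields
\[\OPT\le672H\,\Rev(\M_3)+4\,\Rev(\M_2)+20L+2m\varepsilon,\]
and $20L\le160\,\Rev(\M_1)$ by Lemma~\ref{lem:M1}. This is the stated inequality.

If $\OPT>0$, choose $\varepsilon$ with $2m\varepsilon\le\OPT/837$. The three coefficients sum to at most $836H$, so one of the mechanisms earns at least $\OPT/(837H)$. Some outcome of its coins earns at least the average, and that outcome is a deterministic, DSIC, ex post IR auction.
\end{proof}

The analysis of the core uses only that each type is bounded conditional on the others. We do not know whether this weaker assumption suffices for the whole theorem.

\appendix

\section{Missing Proofs in Sections 2 and 3}\label{app:missing}

\begin{proof}[Proof of Lemma~\ref{lem:cond}]
In Setting I both claims follow directly from the definition. In Setting C, let $b$ be a value of $t^{(j)}_{-i}$ and let $y$ be a value of the signals of all other items. Then
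\[\Pr[t_{ij}=x\mid b,y]=\frac{\Pr[t^{(j)}=(x,b)\mid y]}{\Pr[t^{(j)}_{-i}=b\mid y]}.\]
Changing $y$ changes the numerator and the denominator by a factor of at most $\Gamma$ each. The support of $t_i$ given $t_{-i}$ is a product set, because the support of $(t^{(1)},\dots,t^{(m)})$ is. This proves the first claim. Averaging over $y$ given $b$ proves the second.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:handicap}]
Let
\[\Phi(\lambda)=\kappa\sum_i\lambda_i+\sum_j\E\big[\max\{0,s_{1j},\dots,s_{nj}\}\big].\]
This function is continuous and at least $\kappa\sum_i\lambda_i$, so it has a minimizer on $\mathbb{R}^n_{\ge0}$. For every $\lambda$, ties have probability zero. Dominated convergence then gives $\partial\Phi/\partial\lambda_i=\kappa-\sum_j\Pr[i\text{ leads }j]$. At the minimizer this derivative is nonnegative, and it vanishes if $\lambda_i>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cap}]
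Clearly $\vb_i(S)$ is nonnegative and depends only on the signals in $S$. The choice $A=\emptyset$ gives $\vb_i\le v_i$. Let $A_S$ attain the minimum for $S$. For $S\subseteq S'$, the choice $A_{S'}\cap S$ shows monotonicity. The choice $A_S\cup A_{S'}$ for $S\cup S'$ shows subadditivity. For $j\in S$, the choice $A_{S\setminus\{j\}}\cup\{j\}$ gives the first displayed inequality. Finally,
\[v_i(S)\le v_i(S\setminus A_S)+\sum_{k\in A_S}V_{ik}=\vb_i(S)+\sum_{k\in A_S}(V_{ik}-\lambda_i),\]
which gives the second.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

Let $k=\lfloor\log_4\Gamma\rfloor$. The items are the $m=8k$ pairs in $[k]\times[8]$. A word $w\in[8]^k$ defines the set $S_w=\{(x,w_x):x\in[k]\}$. For a set $A$ of items, let $h(A)$ be the probability that $S_w$ meets $A$ when $w$ is uniform.

For each level $\ell\in[k]$, choose $4k^3$ independent uniform words. For large $k$, some choice has both of the following properties:
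\begin{enumerate}
\item[(a)] Any two of the $4k^4$ words agree in at most $k/4$ positions.
\item[(b)] For every $\ell$ and $A$, the fraction of level-$\ell$ words whose sets meet $A$ is within $1/k$ of $h(A)$.
\end{enumerate}
Indeed, by Hoeffding's inequality and a union bound, (a) fails with probability at most $16k^8e^{-k/32}$, and (b) fails with probability at most $2k\,2^{8k}e^{-8k}$.

\paragraph{The distribution.} The bidder is unit-demand, and her signals are her item values. For each $\ell\in[k]$, with probability $2^{-\ell}$ she draws a uniform level-$\ell$ word $w$. She then has value $2^\ell$ for the items in $S_w$ and $0$ for the others. With the remaining probability all her values are $0$.

Next, independently with probability $\eta=2^{-k}/(2m)$, each value is replaced by a uniform element of $\{0,2,4,\dots,2^k\}$. Every conditional probability of a signal is now at least $\eta/(k+1)$, which exceeds $4^{-k}$ for large $k$. So the type is $\Gamma$-bounded. Call the bidder \emph{clean} if no value is replaced. This has probability at least $1/2$.

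\paragraph{Lotteries.} For each level-$\ell$ word $w$, offer a uniform item of $S_w$ at price $2^{\ell-1}$. A clean bidder with this word gets utility $2^{\ell-1}$ from her own lottery. By (a), she gets at most $2^{\ell-2}$ from any other. Hence $\OPT\ge\frac12\sum_\ell2^{-\ell}2^{\ell-1}=k/4$.

\paragraph{Deterministic mechanisms.} A deterministic truthful mechanism is a menu of priced bundles. We may assume that all prices are nonnegative, since otherwise we can raise them all until the lowest is zero. Let $p_j$ be the lowest price of a bundle that contains $j$, and let $A_s=\{j:p_j\le2^s\}$.

A clean bidder with a level-$\ell$ word $w$ pays either $0$ or $\min_{j\in S_w}p_j$, and she pays at most $2^\ell$. By (b), the revenue from clean bidders is at most
\[\sum_{\ell=1}^k2^{-\ell}\Big(1+\sum_{s=1}^\ell2^s\big(h(A_s)-h(A_{s-1})+2/k\big)\Big)\le1+2(1+2)=7 .\]
The other bidders contribute at most $m\eta2^k\le1$. Every deterministic mechanism, and hence every universally truthful one, earns at most $8\le32\,\OPT/k$. \qed

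\section{Interdependent Values}\label{app:inter}

In Setting C, suppose that bidder $i$ values $S$ at $v_i(t_i,S)+w_i(t_{-i},S)$, where $w_i\ge0$ and $w_i(\cdot,\emptyset)=0$. For $B\subseteq[n]\setminus\{i\}$, let $w_i^B(t_B,S)$ be the minimum of $w_i(t_{-i},S)$ over the types of the bidders outside $B\cup\{i\}$. Assume that $w_i\le w_i^B+w_i^{B'}$ whenever $B$ and $B'$ partition $[n]\setminus\{i\}$. This holds, for example, when $w_i$ is a sum of nonnegative terms, one for each other bidder. The separable form and the sampling step below are due to Eden et al.~\cite{EFFGK19}, who use them for welfare.

\begin{theorem}
In this model, a deterministic, ex post incentive compatible, ex post IR mechanism is an $841(1+\ln\Gamma)$-approximation to the revenue of the best randomized mechanism with these two properties.
\end{theorem}
\begin{proof}
Let $W_w$ be the expected optimal welfare for the valuations $w_i$ alone. Given any admissible mechanism, subtract $w_i(t_{-i},S_i)$ from the payment of each bidder $i$. The result is admissible for the private valuations $v_i$. So the optimal revenue is at most $\OPT+W_w$.

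Conversely, add $w_i(t_{-i},S_i)$ to the payments in the auction of Theorem~\ref{thm:main}. This gives an ex post incentive compatible, ex post IR mechanism with revenue at least $\OPT/(837(1+\ln\Gamma))$.

To earn $W_w/4$, choose a uniformly random set $B$ of bidders. Allocate the items to the bidders outside $B$ so as to maximize $\sum_{i\notin B}w_i^B(t_B,S_i)$, and charge each of them $w_i(t_{-i},S_i)$. No bidder's report affects her own bundle or payment, and utilities are nonnegative. Bidder $i$ lies outside $B$ with probability $1/2$. In that case $w_i^B\ge w_i/2$ on average over $B$, by our assumption. The revenue is therefore at least $W_w/4$, and some fixed $B$ attains this. The better of the two mechanisms has the stated guarantee.
\end{proof}

\end{document}
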